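\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{exs}[thm]{Examples}

\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Sp}{{\rm Sp}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
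\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Finite spaces and exceptional collections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14F08, 06A11, 55P43}

\keywords{Finite space, constructible sheaf, exceptional collection, sphere spectrum}

\begin{abstract}
The derived category of a smooth projective toric variety embeds into the derived category of constructible sheaves on a real torus. We determine the smooth complex projective varieties that admit such an embedding, with the torus replaced by any compact manifold or, equivalently, by a finite topological space. They are the varieties that are defined over $\Qb$ and whose derived category is contained in one with a full exceptional collection. Over an algebraically closed field of any characteristic, we show that a category with a full exceptional collection embeds in this way if and only if it lifts to an \'etale extension of the sphere spectrum. Finally, we prove that no curve or surface is derived equivalent to a finite space.
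\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the comparison between coherent sheaves on a projective variety and sheaves of vector spaces on a finite topological space. Two known results show what can be expected. We write $D^b(X)$ for the bounded derived category of coherent sheaves on $X$. For a compact real analytic manifold $M$ and a field $k$, we write $D^b_c(M,k)$ for the bounded derived category of constructible sheaves. The first result is the coherent--constructible correspondence of Bondal and Fang--Liu--Treumann--Zaslow (\cite{Bondal}, \cite{FLTZ}, \cite{Treumann}, \cite{Kuwagaki}).
\medskip

{\bf Theorem 1.} {\sl If $X$ is a smooth complex projective toric variety of dimension $n$, there is a fully faithful functor $D^b(X)\to D^b_c((S^1)^n,\CC)$.}
\medskip

After a triangulation has been chosen, this functor takes values in the category $D^b(P,\CC)$ of complexes of sheaves on a finite space $P$, the poset of faces. The second result, due to Ladkani \cite{Ladkani2}, shows that for some orbifolds one even gets an equivalence.
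\medskip

{\bf Theorem 2.} {\sl If $X$ is a weighted projective line with two or three weights, there is a finite space $P$ such that $D^b(X)\simeq D^b(P,k)$.}
\medskip

Both theorems use a combinatorial presentation of $X$. The same holds for the generalization by Favero and Huang \cite{FaveroHuang}, which treats certain algebras whose relations are equalities between paths. It is natural to ask how far the correspondence reaches: for which smooth projective $X$ does $D^b(X)$ embed into some $D^b_c(M,k)$? Embeddings in the opposite direction always exist at the level of finite spaces, since by Orlov \cite{Orlov} every category with a full exceptional collection embeds into some $D^b(X)$. Over the complex numbers our answer (Theorem \ref{varieties}) resembles Belyi's theorem \cite{Belyi}.
\medskip

{\bf Theorem 3.} {\sl For a smooth complex projective variety $X$, the following conditions are equivalent:
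\begin{enumerate}
\item $D^b(X)$ embeds into $D^b_c(M,\CC)$ for some compact manifold $M$, which may be taken to be a sphere.
\item $D^b(X)$ embeds into $D^b(P,\CC)$ for some finite space $P$.
\item $X$ is defined over $\Qb$, and $D^b(X)$ embeds into a category with a full exceptional collection.
\end{enumerate}}
\medskip

Thus Grassmannians, quadrics and all rational surfaces over $\Qb$ have such an embedding, while a very general cubic surface has none.

In positive characteristic the field of definition is not the right invariant. Sheaves on a finite space make sense with coefficients in the sphere spectrum $\Sph$, and the criterion is expressed in terms of $\Sph$ (Theorem \ref{main}).
\medskip

{\bf Theorem 4.} {\sl Let $k$ be an algebraically closed field and $\T$ a $k$-linear category with a full exceptional collection. Then $\T$ embeds into $D^b(P,k)$ for some finite space $P$ if and only if $\T$ is obtained by base change from a category with a full exceptional collection over an \'etale $\Sph$-algebra.}
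\medskip

In characteristic zero this says that $\T$ is defined over $\Qb$. In characteristic $2$ we exhibit a category that lifts to $\ZZ$ and does not embed, the obstruction being the Hopf map (Example \ref{hopf}).

In Section \ref{Section-Models} we study the categories that can be cut out, by finitely many equations, inside the sheaves of spectra on a finite space. The main result is Theorem \ref{extension}: this class is closed under one-point extensions. Its proof is the only place where polyhedra are constructed. In Section \ref{Section-Cells} we deduce that the modules over any finite cellular spectral category belong to the class (Theorem \ref{cellular-model}). The reduction of a cell attachment to a gluing followed by a localization is known for dg categories from the work of Efimov \cite{Efimov}; here the gluing has to be performed by a poset.

Section \ref{Section-Lifting} contains the two halves of Theorem 4. To construct the embedding, we choose a cell structure over $\Sph$, which is usually infinite, and truncate it without changing the extensions between simple modules. This step follows the pattern of Wall's finiteness theory \cite{Wall}. The converse rests on the rigidity of exceptional objects. In Section \ref{Section-Varieties} we pass to varieties and prove Theorem 3.

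Section \ref{Section-Equivalences} considers whether the embedding can be an equivalence, as it is in Theorem 2. We show that this never happens for a curve or a surface (Theorem \ref{surfaces}). We do not settle this last question in dimension three or more. Nor do we describe the image of our embeddings by a condition on the microsupport, as can be done in the toric case.

\section{Preliminaries}

We work with stable $\infty$-categories, following \cite{HA}. The category of spectra is $\Sp$, and $\Hom$ denotes the mapping spectrum. Over an ordinary ring, linear stable $\infty$-categories may be read as pretriangulated dg categories. An {\it embedding} is a fully faithful exact functor, linear over the ring of coefficients. A set of objects {\it generates} a small stable category if it is contained in no proper thick subcategory. The field $k$ is always algebraically closed, and varieties are connected.

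\subsection{Finite spaces and constructible sheaves}

By a {\it finite space} we mean a finite poset $P$, with the topology generated by the subsets $U_p=\{q: q\geq p\}$. A sheaf on $P$ is a covariant functor $p\mapsto F_p$. For a connective $E_\infty$-ring $R$ we put
\[ D^b(P,R)=\Fun(P,\Perf R).\]
For $R=k$ this is the bounded derived category of sheaves of finite-dimensional vector spaces, studied in \cite{Ladkani1}. Let $R_{U_p}$ be the sheaf which is constant with value $R$ on $U_p$ and zero elsewhere. Then $\Hom(R_{U_p},F)=F_p$.

\begin{prop}\label{manifolds} Let $\T$ be a $k$-linear category generated by finitely many objects. The following conditions are equivalent:
\begin{enumerate}
\item $\T$ embeds into $D^b(P,k)$ for a finite space $P$.
\item $\T$ embeds into $D^b_c(S^N,k)$ for some $N$.
\item $\T$ embeds into $D^b_c(M,k)$ for a compact real analytic manifold $M$.
\end{enumerate}
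\end{prop}

\begin{proof} Let $Q$ be the poset of faces of a finite simplicial complex $K$, ordered by inclusion. Then $D^b(Q,k)$ is the category of complexes on $|K|$ that are constructible for the triangulation (\cite{KS}, \S 8.1). Finitely many objects of $D^b_c(M,k)$ are constructible for a common triangulation (\cite{KS}, \S 8.2). This gives (3) $\Rightarrow$ (1), and (2) $\Rightarrow$ (3) is trivial.

For (1) $\Rightarrow$ (2), let $K$ be the complex of chains of $P$ and define $f\colon Q\to P$ by $f(\sigma)=\max\sigma$. For $p\leq p'$ the poset $\{\sigma: p\leq \max\sigma\leq p'\}$ is contractible, because $\sigma\subseteq\sigma\cup\{p'\}\supseteq\{p'\}$. By cofinality, the limit of $f^*F$ over $f^{-1}(U_p)$ is the limit of $F$ over $U_p$, which is $F_p$. Hence $F\to f_*f^*F$ is an equivalence and $f^*$ is an embedding. It remains to place $K$ in the boundary of a simplex and extend by zero.
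\end{proof}

\subsection{Exceptional categories}\label{Subsect-Exceptional}

\begin{defn} Let $R$ be a connective $E_\infty$-ring. Objects $E_1,\dots,E_n$ of an $R$-linear stable category form an {\it exceptional collection} if $R\to\Hom(E_i,E_i)$ is an equivalence, $\Hom(E_j,E_i)=0$ for $j>i$, and every $\Hom(E_i,E_j)$ is a perfect $R$-module. The collection is {\it full} if it generates. An {\it exceptional $R$-category} is an idempotent complete $R$-linear stable category with a full exceptional collection.
\end{defn}

For instance, $D^b(P,R)$ is exceptional, with the collection $\{R_{U_p}\}$ suitably ordered.

Let $\T$ be exceptional. Let $\A$ be the $R$-linear category with objects $1,\dots,n$ and $\A(j,i)=\Hom(E_i,E_j)$. Modules will be covariant functors. The functor $F\mapsto \Hom(E_\bullet,F)$ identifies $\T$ with the category $\Perf\A$ of perfect $\A$-modules. The base change along $R\to R'$ is $\T\otimes_RR'=\Perf(\A\otimes_RR')$. We use two standard facts.

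(a) An $\A$-module $M$ is perfect if and only if each $M_i$ is a perfect $R$-module. The category $\Perf\A$ is generated by the modules $S_i$, where $S_i$ has value $R$ at $i$ and $0$ elsewhere. Both statements follow by induction on $n$.

(b) The category $\A$ is determined by its restriction to $\{1,\dots,n-1\}$ together with the perfect module $\Hom(E_\bullet,E_n)$ over that restriction, and this module can be prescribed arbitrarily. Categories of perfect modules commute with filtered colimits of rings. Hence, by induction on $n$, an exceptional category over a filtered colimit $\colim R_\lambda$ comes from some $R_\lambda$.

\subsection{\'Etale extensions of the sphere}

An $E_\infty$-ring $R$ is {\it \'etale over $\Sph$} if $\pi_0R$ is an \'etale $\ZZ$-algebra and $\pi_mR=\pi_m\Sph\otimes\pi_0R$ for all $m$. The functor $\pi_0$ is an equivalence between these rings and the \'etale $\ZZ$-algebras (\cite{HA}, Theorem 7.5.0.6). For such an $R$, the multiplication $R\otimes_\Sph R\to R$ is the projection onto a direct factor. Moreover $R\otimes_\Sph k$ is a finite product of copies of $k$, one for each morphism $R\to k$.

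\begin{defn} An exceptional $k$-category $\T$ {\it lifts to the sphere} if there are an \'etale $\Sph$-algebra $R$, a morphism $R\to k$ and an exceptional $R$-category $\T_R$ such that $\T\simeq\T_R\otimes_Rk$.
\end{defn}

\begin{prop}\label{char0} If $k$ has characteristic zero, then $\T$ lifts to the sphere if and only if it is the base change of an exceptional $\Qb$-category.
\end{prop}

\begin{proof} Every morphism $R\to k$ factors through $\Qb$, which gives one implication. For the other, write $\Qb$ as the filtered union of its \'etale $\ZZ$-subalgebras. The colimit of the corresponding \'etale $\Sph$-algebras has homotopy groups $\pi_m\Sph\otimes\Qb$. These vanish for $m>0$ by Serre's finiteness theorem, so the colimit is $\Qb$. Now apply \ref{Subsect-Exceptional}(b).
\end{proof}

\section{Models on finite spaces}\label{Section-Models}

Let $P$ be a finite space. The compact objects of $\Fun(P,\Sp)$ are the sheaves whose stalks are finite spectra. Each of them is built from finitely many shifts of the $\Sph_{U_p}$. We call a functor $\Fun(P,\Sp)\to\Sp$ {\it finite} if it has the form $\Hom(Z,-)$ with $Z$ compact. Equivalently, it has the form $F\mapsto N\otimes_PF$, where $N$ is a presheaf of finite spectra on $P$.

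\begin{defn} A {\it model} of a stable category $\Cc$ consists of a finite space $P$, finitely many finite functors on $\Fun(P,\Sp)$, and an equivalence between $\Cc$ and the full subcategory on which these functors vanish. Once a model is fixed, a functor $\Cc\to\Sp$ is called {\it finite} if it is the restriction of a finite functor.
\end{defn}

The subcategory $\Cc\subseteq\Fun(P,\Sp)$ is closed under limits and colimits, so the inclusion has a left adjoint $\ell$. If $\Phi\colon\Cc\to\Sp$ is finite, the subcategory of $\Cc$ where $\Phi$ vanishes has a model on the same space $P$. The finite functors on $\Cc$ restrict to finite functors on it.

\begin{prop}\label{cofibres} Let $\Cc$ be a category with a model. The cofibre of any natural transformation between finite functors on $\Cc$ is finite.
\end{prop}

\begin{proof} Let $Z_1,\dots,Z_r$ be the compact objects whose right orthogonal is $\Cc$. The restriction of $\Hom(Z,-)$ to $\Cc$ is $\Hom(\ell Z,-)$. Hence a natural transformation between finite functors is a morphism $\ell Z'\to\ell Z$ with $Z$ and $Z'$ compact. By \cite{Neeman}, Theorem 2.1, $\ell$ induces a fully faithful functor on the Verdier quotient of the compact objects by the thick subcategory generated by the $Z_i$. Therefore the fibre of $\ell Z'\to\ell Z$ is $\ell Z''$ for a compact $Z''$.
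\end{proof}

\subsection{Labelled complexes}

\begin{defn} A {\it labelled complex} over $P$ is a finite simplicial complex $K$ with a map $g$ from its simplices to $P$, such that $g(\tau)\geq g(\sigma)$ whenever $\tau$ is a face of $\sigma$.
\end{defn}

The simplices with label $\geq p$ form a subcomplex $K_p$, and $p\mapsto |K_p|$ is a presheaf of spaces $K_\bullet$ on $P$. Let $Q(K)$ be the set of simplices, ordered by {\it reverse} inclusion. Then $g\colon Q(K)\to P$ is monotone, and we define
\[ \Gamma_K(F)=\colim_{Q(K)}\, g^*F .\]
This functor preserves colimits. Its value on $\Sph_{U_p}$ is $\Sigma^\infty_+|K_p|$, naturally in $p$, because $g^{-1}(U_p)=Q(K_p)$. Hence
\[ \Gamma_K(F)=\Sigma^\infty_+K_\bullet\otimes_PF.\]
For a subcomplex $L\subseteq K$, we denote by $\Gamma_{K,L}$ the cofibre of $\Gamma_L\to\Gamma_K$.

\begin{prop}\label{labelled} For every finite functor $\Phi$ on $\Fun(P,\Sp)$ there are an integer $m\geq 0$ and a pair of labelled complexes $L\subseteq K$ such that $\Sigma^m\Phi\simeq\Gamma_{K,L}$.
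\end{prop}

\begin{proof} Write $\Phi=N\otimes_P-$. Let $h_p$ be the presheaf of spaces represented by $p$; its value at $q$ is a point if $q\leq p$, and is empty otherwise. Call a presheaf $Y$ of pointed spaces {\it cellular} if it is obtained from the point by taking, finitely many times, the cofibre of a morphism with source $(h_p)_+\wedge S^j$, where $j\geq 0$. The suspension of a cellular presheaf is cellular.

First we show that $\Sigma^mN\simeq\Sigma^\infty Y$ for some $m$ and some cellular $Y$. The presheaf $N$ is obtained from $0$ by successive cofibres of morphisms with source $\Sigma^j\Sigma^\infty_+h_p$, $j\in\ZZ$. Assume that $\Sigma^mN\simeq\Sigma^\infty Y$, and let $N'$ be the cofibre of one more such morphism. This morphism is an element of the stable homotopy group $\pi^s_{j+m}Y(p)$. After increasing $m$ and suspending $Y$ accordingly, it is represented by a pointed map $S^{j+m}\to Y(p)$. The cofibre $Y'$ of $(h_p)_+\wedge S^{j+m}\to Y$ is cellular, and $\Sigma^mN'\simeq\Sigma^\infty Y'$.

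Next we realize $Y$. Let $L$ be the complex of chains of $P$, each chain being labelled by its minimum. Then $L_p$ is a cone with vertex $p$, so $L_\bullet$ is equivalent to the point. Suppose that $K\supseteq L$ satisfies $K_\bullet\simeq Y$, with $L_\bullet$ as base point, and let $Y'$ be the cofibre defined by a map $S^j\to Y(p)\simeq|K_p|$. Replace this map by a simplicial approximation, glue its simplicial mapping cone to $K$, and give the label $p$ to all the new simplices. The result $K'$ is a labelled complex, because a face of a new simplex is either new or in $K_p$. For $q\leq p$ the complex $K'_q$ is $K_q$ with the given cell attached, and for the other $q$ one has $K'_q=K_q$. Hence $K'_\bullet\simeq Y'$.

By induction we obtain a pair $(K,L)$ with $\Gamma_{K,L}\simeq\Sigma^\infty Y\otimes_P-\simeq\Sigma^m\Phi$.
\end{proof}

\subsection{One-point extensions}

Given a functor $\Phi\colon\Cc\to\Sp$, let $\Cc_\Phi$ be the category of triples $(M,V,\varphi)$, where $M\in\Cc$, $V\in\Sp$ and $\varphi\colon\Phi(M)\to V$.

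\begin{thm}\label{extension} Suppose that $\Cc$ has a model and that $\Phi$ is finite. Then $\Cc_\Phi$ has a model for which the functor $(M,V,\varphi)\mapsto V$ is finite, and so is the functor $(M,V,\varphi)\mapsto\Psi(M)$ for every finite functor $\Psi$ on $\Cc$.
\end{thm}

\begin{proof} Extend $\Phi$ to a finite functor on $\Fun(P,\Sp)$. It is enough to treat the case $\Cc=\Fun(P,\Sp)$, since the equations of $\Cc$ can be imposed afterwards. Write $\Sigma^m\Phi\simeq\Gamma_{K,L}$ by Proposition \ref{labelled}.

Let $P_1=Q(L)\sqcup Q(K)\sqcup P$ be the mapping cylinder of
\[ Q(L)\longrightarrow Q(K)\longrightarrow P.\]
That is, each of the three parts keeps its order, and an element $x$ is smaller than an element $y$ of a later part when the image of $x$ in that part is $\leq y$. The retraction $r\colon P_1\to P$ is left adjoint to the inclusion. Hence $r^*$ is fully faithful, and its image consists of the sheaves $G$ such that $G_x\to G_{r(x)}$ is an equivalence for every $x$.

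Now let $P'=P_1\sqcup\{u,v\}$, where
\[ \{x:x<u\}=Q(L),\qquad \{x:x<v\}=Q(L)\sqcup Q(K)\sqcup\{u\},\]
and no element of $P_1$ lies above $u$ or $v$. Consider the sheaves $G$ on $P'$ such that $G_u=0$ and $G_{\vert P_1}=r^*F$ for some $F$. These conditions express the vanishing of finitely many finite functors.

Extending a sheaf to a new maximal element amounts to giving a morphism out of its colimit over the smaller elements. The condition $G_u=0$ leaves no choice at $u$. The set $\{x:x<v\}$ is the union of the closed subsets $Q(L)\sqcup Q(K)$ and $Q(L)\sqcup\{u\}$, whose intersection is $Q(L)$. The colimits of $G$ over these three subsets are $\Gamma_K(F)$, $0$ and $\Gamma_L(F)$. So the colimit over $\{x:x<v\}$ is $\Gamma_{K,L}(F)$.

Thus our sheaves are the triples $(F,\,G_v,\,\Sigma^m\Phi(F)\to G_v)$. Putting $V=\Sigma^{-m}G_v$ identifies them with $\Cc_\Phi$. The functors in the statement are finite because they are built from stalks of $G$.
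\end{proof}

\section{Cellular categories}\label{Section-Cells}

Fix a finite set $I$. An {\it $I$-category} is a spectral category with set of objects $I$, that is, an associative algebra in the monoidal category of $I\times I$ matrices of spectra. The initial one is denoted by $\Sph_I$.

Let $\V$ be a presentable stable category. A module in $\V$ over an $I$-category $\B$ consists of objects $M_i\in\V$ and coherent actions $\B(i,j)\otimes M_i\to M_j$. These modules form a category $\Mod_\B(\V)=\Mod_\B(\Sp)\otimes\V$. The functor $\B\mapsto\Mod_\B(\V)$ takes pushouts to pullbacks and sequential colimits to limits (\cite{HA}, \S\S 4.8.4--4.8.5).

\begin{defn} Let $d\geq 0$ and $z\in\pi_{d-1}\B(i,j)$. Let $\G$ be the free $I$-category on a sphere $\Sigma^{d-1}\Sph$ of morphisms from $i$ to $j$. The class $z$ gives a morphism $\G\to\B$, and the zero class gives $\G\to\Sph_I$. We say that the pushout $\B'$ is obtained from $\B$ by {\it attaching a $d$-cell from $i$ to $j$} along $z$. An $I$-category is {\it finite cellular} if it is obtained from $\Sph_I$ by attaching finitely many cells.
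\end{defn}

If $\B$ is connective, the cofibre $\B'/\B$ is $d$-connective. This follows from the filtration of $\B'$ by the number of occurrences of the new cell (\cite{SchwedeShipley}, proof of Lemma 6.2).

\begin{prop}\label{cell-sequence} With the above notation, for $M,M'\in\Mod_{\B'}(\V)$ there is a natural fibre sequence
\[ \Hom_{\B'}(M,M')\to\Hom_\B(M,M')\to\Hom_\V(\Sigma^dM_i,M'_j).\]
\end{prop}

\begin{proof} A $\G$-module is a family $(M_l)$ with a morphism $\Sigma^{d-1}M_i\to M_j$. So there is a fibre sequence
\[ \Hom_\G(M,M')\to\Hom_{\Sph_I}(M,M')\to\Hom_\V(\Sigma^{d-1}M_i,M'_j).\]
Restriction along $\G\to\Sph_I$ gives a section $s$ of the first arrow. The cofibre of $s$ is the fibre of that arrow, namely $\Hom_\V(\Sigma^dM_i,M'_j)$. The map $\Hom_{\B'}\to\Hom_\B$ is a pullback of $s$, so it has the same cofibre.
\end{proof}

\begin{cor}\label{cell-smooth} A finite cellular $I$-category $\B$ is compact as a bimodule over itself.
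\end{cor}

\begin{proof} Let $\V$ be the category of right $\B$-modules, so that $\Mod_\B(\V)$ is the category of bimodules. The components of the diagonal bimodule are compact objects of $\V$. By Proposition \ref{cell-sequence} and induction on the cells, $\Hom_\B(\B,-)$ preserves filtered colimits.
\end{proof}

\begin{thm}\label{cellular-model} If $\B$ is finite cellular, then $\Mod_\B(\Sp)$ has a model for which the functors $M\mapsto M_i$ are finite.
\end{thm}

\begin{proof} For $\Sph_I$ we take the discrete space $I$. Assume the statement for $\B$, and attach a cell along $z\in\pi_{d-1}\B(i,j)$. The class $z$ acts by a natural transformation $\zeta\colon\Sigma^{d-1}M_i\to M_j$. Its cofibre $\Phi(M)$ is a finite functor, by Proposition \ref{cofibres}.

By the pullback description of $\Mod_{\B'}(\Sp)$, a $\B'$-module is a $\B$-module $M$ together with a null-homotopy of $\zeta$. This is the same as a retraction of $M_j\to\Phi(M)$. It is also the same as a morphism $\varphi\colon\Phi(M)\to V$ such that the composite $M_j\to V$ is an equivalence. Hence $\Mod_{\B'}(\Sp)$ is the full subcategory of $\Mod_\B(\Sp)_\Phi$ on which the cofibre of $M_j\to V$ vanishes. By Theorem \ref{extension} the category $\Mod_\B(\Sp)_\Phi$ has a model, and by Proposition \ref{cofibres} this cofibre is a finite functor on it.
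\end{proof}

\begin{cor}\label{cellular-embedding} Let $\B$ be finite cellular. The full subcategory of $\Mod_\B(D(k))$ formed by the modules with perfect components embeds into $D^b(P,k)$ for a finite space $P$.
\end{cor}

\begin{proof} Let $\iota\colon\Mod_\B(\Sp)\to\Fun(P,\Sp)$ be a model. Both $\iota$ and its left adjoint $\ell$ preserve colimits, and the counit $\ell\iota\to{\rm Id}$ is an equivalence. This adjunction can be tensored with $D(k)$, which gives an embedding
\[ \Mod_\B(D(k))\to\Fun(P,D(k)).\]
The functor $M\mapsto(\iota M)_p$ is corepresented by the compact module $\ell(\Sph_{U_p})$. So it lies in the thick subcategory generated by the functors $M\mapsto M_i$. The same is true after tensoring with $D(k)$. Hence a module with perfect components goes to a sheaf with perfect stalks.
\end{proof}

\section{Lifting to the sphere}\label{Section-Lifting}

\subsection{From liftings to embeddings}

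Let $R$ be \'etale over $\Sph$. Let $\T_R$ be an exceptional $R$-category, with collection $E_1,\dots,E_n$ and associated category $\A$. After replacing $E_i$ by $\Sigma^{ci}E_i$, with $c$ large, we may assume that $\A(i,j)$ is $1$-connective for $i\neq j$. We forget the $R$-linear structure and regard $\A$ as an $I$-category, where $I=\{1,\dots,n\}$.

\begin{prop}\label{finite-type} There is a sequence $\Sph_I=\B_{-1}\to\B_0\to\B_1\to\cdots$ with colimit $\A$, in which $\B_d$ is obtained from $\B_{d-1}$ by attaching finitely many $d$-cells. For $d\geq 2$, all these cells are attached along classes of $\B_{d-1}$.
\end{prop}

\begin{proof} First, $\A$ is a compact bimodule over $\Sph$. Indeed, it is perfect over $\A\otimes_R\A^{\rm op}$ by \ref{Subsect-Exceptional}(a). Moreover $\A\otimes_R\A^{\rm op}$ is a direct factor of $\A\otimes_\Sph\A^{\rm op}$, because $R$ is a direct factor of $R\otimes_\Sph R$.

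The category $\pi_0\A$ has endomorphism ring $\pi_0R$ at each object, and no other nonzero morphisms. The ring $\pi_0R$ is finitely presented as an associative ring. Attaching a $0$-cell for each generator and a $1$-cell for each relation, we get a finite cellular $\B$ and a morphism $\B\to\A$ that is bijective on $\pi_0$.

Now let $\B\to\A$ be any morphism from a finite cellular category that is bijective on $\pi_0$. Assume that $C=\A/\B$ is $d$-connective, with $d\geq 1$. Let $J$ be the fibre of the multiplication $\A\otimes_\B\A\to\A$. It is a compact $\A$-bimodule, by Corollary \ref{cell-smooth} and the first paragraph. The multiplication has the section $\A\otimes_\B\B\to\A\otimes_\B\A$, so $J\simeq\A\otimes_\B C$ as $\B$-bimodules. Therefore $J$ is $d$-connective and $\pi_dJ=\pi_dC$. The lowest homotopy group of a compact module over a connective ring is finitely generated. Hence $\pi_dC$ is a finitely generated bimodule over $\pi_0\A=\pi_0\B$.

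An element of $\pi_dC(i,j)$ is represented by a class of $\pi_{d-1}\B(i,j)$ together with a null-homotopy of its image in $\A$. Attach a $d$-cell for each element of a finite set of generators. We obtain a factorization $\B\to\B'\to\A$ in which $\B'/\B$ is $d$-connective and $\pi_d(\B'/\B)\to\pi_dC$ is surjective. So $\A/\B'$ is $(d+1)$-connective. Also $\B'\to\A$ is still bijective on $\pi_0$, since $\pi_0\B\to\pi_0\B'$ is surjective. We repeat this step for $d=1,2,\dots$
\end{proof}

\begin{thm}\label{sufficient} If an exceptional $k$-category $\T$ lifts to the sphere, then it embeds into $D^b(P,k)$ for a finite space $P$.
\end{thm}

\begin{proof} Write $\T=\T_R\otimes_Rk=\Perf(\A\otimes_Rk)$, with $\A$ as above. Since $k$ is a direct factor of $R\otimes_\Sph k$, the category $\A\otimes_Rk$ is a direct factor of $\A\otimes_\Sph k$. Hence $\T$ is a full subcategory of $\Mod_\A(D(k))$, generated by the modules $S_i$. By Corollary \ref{cellular-embedding}, it is enough to find a finite cellular $\B$ and a morphism $\B\to\A$ such that
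\[ \Hom_\A(S_i,S_j)\to\Hom_\B(S_i,S_j) \]
is an equivalence for all $i,j$.

Fix $i$ and $j$. With the notation of Proposition \ref{finite-type}, put
\[ Z=\Hom_\A(S_i,S_j),\qquad Z_d=\Hom_{\B_d}(S_i,S_j).\]
Then $Z=\lim Z_d$, and $Z_{-1}$ is concentrated in degree $0$. By Proposition \ref{cell-sequence}, the fibre of $Z_d\to Z_{d-1}$ is concentrated in cohomological degree $d+1$, where it has one copy of $k$ for each $d$-cell from $i$ to $j$. It follows that $Z_d$ has no cohomology above degree $d+1$, and that $H^l(Z)=H^l(Z_d)$ for $l\leq d$.

Since $\T$ is exceptional, $Z$ is bounded. Choose $d\geq 1$ such that $H^l(Z)=0$ for $l>d+1$, simultaneously for all pairs $(i,j)$. Let $\Theta_{ij}$ be the set of $(d+1)$-cells from $i$ to $j$. As $H^{d+1}(Z)=H^{d+1}(Z_{d+1})$, there is an exact sequence
\[ 0\to H^{d+1}(Z)\to H^{d+1}(Z_d)\overset\delta\longrightarrow k^{\Theta_{ij}}.\]
Choose a subset $\Xi_{ij}\subseteq\Theta_{ij}$ such that the projection $\rho\colon k^{\Theta_{ij}}\to k^{\Xi_{ij}}$ maps the image of $\delta$ isomorphically onto $k^{\Xi_{ij}}$.

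Let $\B$ be obtained from $\B_d$ by attaching only the cells in the sets $\Xi_{ij}$, for all $i,j$. Then $\Hom_\B(S_i,S_j)$ is the fibre of a morphism $Z_d\to k^{\Xi_{ij}}[-d-1]$ that induces $\rho\delta$ in cohomology. The map $\rho\delta$ is surjective and has the same kernel as $\delta$. Hence $Z\to\Hom_\B(S_i,S_j)$ is an isomorphism on every cohomology group.
\end{proof}

\subsection{From embeddings to liftings}

\begin{thm}\label{necessary} Let $E_1,\dots,E_n$ be an exceptional collection in $D^b(P,k)$. There are an \'etale $\Sph$-algebra $R$, a morphism $R\to k$ and an exceptional collection $\widetilde E_1,\dots,\widetilde E_n$ in $D^b(P,R)$ such that $\widetilde E_i\otimes_Rk\simeq E_i$.
\end{thm}

\begin{proof} (1) {\it Lifting to an \'etale $\ZZ$-algebra.} Represent each $E_i$ by a bounded complex of finite sums of sheaves $k_{U_p}$. The underlying graded sheaves are defined over $\ZZ$. Let $W$ be the affine $\ZZ$-scheme of finite type that parametrizes $n$-tuples of differentials on them. Let $G$ be the product of their groups of graded automorphisms. It is smooth, being open in an affine space. Our collection is a point $w\in W(k)$.

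The obstruction to lifting a differential along a small extension of local Artin rings lies in the group $\Ext^2$ of the complex over the residue field. These groups vanish at $w$, so $W$ is smooth over $\ZZ$ at every point of the orbit $G(k)w$. The tangent space of $W_k$ at $w$ is the space of cocycles of degree $1$ in the endomorphism complexes. The image of the tangent map of $G_k\to W_k$, $g\mapsto gw$, is the space of coboundaries. Since $\Ext^1(E_i,E_i)=0$, the orbit is open in $W_k$.

Hence the orbit contains a point whose coordinates are algebraic over the prime field. Its image in $W$ is a closed point of a fibre of $W\to\Spec\ZZ$, with separable residue field, at which $W$ is smooth. Through it passes a subscheme $\Spec R_0$ that is \'etale over $\ZZ$ (\cite{EGA}, 17.16.3). We thus have a morphism $R_0\to k$ and objects $E_i^0\in D^b(P,R_0)$ with $E_i^0\otimes_{R_0}k\simeq E_i$.

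The complexes $\Hom(E_i^0,E_j^0)$ are perfect and commute with base change. After inverting an element of $R_0$, the $E_i^0$ form an exceptional collection.

(2) {\it Lifting along the Postnikov tower.} Let $R$ be the \'etale $\Sph$-algebra with $\pi_0R=R_0$, and let $E^0$ be one of the $E_i^0$. For $m\geq 1$ put $\Pi=\Sigma^{m+1}\pi_mR$. Then
\[ \tau_{\leq m}R\simeq\tau_{\leq m-1}R\times_{R_0\oplus\Pi}R_0,\]
where $R_0\oplus\Pi$ is the trivial square-zero extension (\cite{HA}, \S 7.4.1). The functor $\Perf$ preserves this fibre product, and $\Perf R=\lim\Perf\tau_{\leq m}R$ (\cite{SAG}, \S\S 16.2 and 19.2). The same then holds for $D^b(P,-)$.

Suppose that $E^0$ has been lifted to $\tau_{\leq m-1}R$, and let $E'$ be the base change of this lifting to $R_0\oplus\Pi$. As a sheaf of $R_0$-modules, $E'$ is an extension of $E^0$ by $E^0\otimes\Pi$. Its class lies in
\[ \Ext^1(E^0,E^0\otimes\Pi)=\pi_{-1}\Pi=0,\]
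where we have used that $\Hom(E^0,E^0)=R_0$. A splitting induces an equivalence $E^0\otimes_{R_0}(R_0\oplus\Pi)\to E'$, and hence a lifting to $\tau_{\leq m}R$.

In the limit we obtain objects $\widetilde E_i\in D^b(P,R)$. They form an exceptional collection, because a perfect $R$-module vanishes as soon as its base change to $R_0$ does.
\end{proof}

\begin{thm}\label{main} For an exceptional $k$-category $\T$, the following conditions are equivalent:
\begin{enumerate}
\item $\T$ embeds into $D^b(P,k)$ for a finite space $P$.
\item $\T$ embeds into $D^b_c(M,k)$ for a compact real analytic manifold $M$, which may be taken to be a sphere.
\item $\T$ lifts to the sphere.
\end{enumerate}
In characteristic zero, they hold if and only if $\T$ is the base change of an exceptional $\Qb$-category.
\end{thm}

\begin{proof} Conditions (1) and (2) are equivalent by Proposition \ref{manifolds}, and (3) $\Rightarrow$ (1) is Theorem \ref{sufficient}. For (1) $\Rightarrow$ (3), apply Theorem \ref{necessary} to the image of a full exceptional collection, and let $\T_R$ be the thick subcategory generated by the $\widetilde E_i$. The last statement is Proposition \ref{char0}.
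\end{proof}

\begin{ex}\label{hopf} {\it A category over $\ZZ$ whose reduction modulo $2$ does not embed.} Let $Y=S^3\cup_\eta e^5$ be the suspension of the complex projective plane, $\eta$ being the Hopf map. Let $Q$ be the poset of faces of a triangulation of $Y$, and let $P$ be $Q$ with a maximum $t$ added. Define $N\in D^b(P,\ZZ)$ as follows: $N_t=0$, and $N_{\vert Q}$ is the cone of the morphism $\ZZ[-1]\to\ZZ[2]$ of constant sheaves given by a generator of $H^3(Y,\ZZ)$. By \ref{Subsect-Exceptional}(b), there is an exceptional $\ZZ$-category $\T_\ZZ$ generated by $D^b(P,\ZZ)$ and one further object $E$, with $\Hom(\ZZ_{U_\bullet},E)=N$. By Theorem \ref{main}, $\T_\ZZ\otimes\CC$ embeds into the derived category of a finite space. We show that $\T_\ZZ\otimes k$ does not, when $k$ has characteristic $2$.

Otherwise, Theorem \ref{necessary} lifts the collection $\{k_{U_p},E\}$ to a collection $\{F_p,\widetilde E\}$ over some $R$. We localize $R$ at the kernel of $\pi_0R\to k$, so that $\pi_0R$ is local and $\pi_1R=(\pi_0R/2)\,\eta\neq 0$. By Nakayama's lemma, $\Hom(F_q,F_p)$ is free of rank one if $p\leq q$ and is zero otherwise, and a composite of generators is a generator. Choose generators $a_p\colon F_t\to F_p$. The space of morphisms $F_q\to F_p$ under $F_t$ is contractible if $p\leq q$, and empty otherwise. Hence $p\mapsto F_p$ is a functor on $P^{\rm op}$, and $\widetilde N=\Hom(F_\bullet,\widetilde E)$ is an object of $D^b(P,R)$ that lifts $N\otimes k$.

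Again by Nakayama's lemma, $\widetilde N_{\vert Q}$ is a local system on $Y$. Its stalk $V$ reduces to $k\oplus k[2]$. So there is a cofibre sequence
\[ R\overset\alpha\longrightarrow V\overset\beta\longrightarrow\Sigma^2R.\]
The restriction of the local system to $S^3$ has a clutching map $c\colon S^2\to\Aut(V)$. Composing $c$ with $f\mapsto\beta f\alpha$ gives an element $e\in\pi_2(\Sigma^2R)=\pi_0R$. This element is a unit, because the extension that defines $N\otimes k$ does not split on $S^3$. On the other hand, the local system extends over the $5$-cell, so $c\circ\eta$ is null-homotopic. Hence $e\eta=0$ in $\pi_1R$, a contradiction.
\end{ex}

\section{From varieties to finite spaces}\label{Section-Varieties}

In this section $k=\CC$. The next proposition is a form of the rigidity of semiorthogonal decompositions, for which see \cite{BOR}. We include a direct proof.

\begin{prop}\label{rigid} Every admissible subcategory $\T\subseteq D^b(P,\CC)$ is generated by an object defined over a number field.
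\end{prop}

\begin{proof} Projecting a generator of $D^b(P,\CC)$, we get a generator $G$ of $\T$ and a generator $G'$ of its left orthogonal. Thus $\Hom(G',G)=0$, and $G\oplus G'$ generates $D^b(P,\CC)$. The two objects and the two properties descend to a finitely generated $\Qb$-subalgebra $O\subset\CC$. For every homomorphism $s\colon O\to\CC$, the thick subcategory $\langle G_s\rangle$ is then the right orthogonal of $G'_s$.

The perfect complex $\Hom(p_1^*G',p_2^*G)$ on $\Spec O\times_{\Qb}\Spec O$ vanishes on the diagonal, hence on an open neighborhood $\Omega$ of it. Let $s$ be a $\Qb$-point of $\Spec O$ and let $\gamma\colon O\to\CC$ be the inclusion. The open set $\Omega$ contains $(s,s)$, and $\gamma$ lies over the generic point, so $\Omega$ contains $(s,\gamma)$ and $(\gamma,s)$. This means that $G_\gamma\in\langle G_s\rangle$ and $G_s\in\langle G_\gamma\rangle$. Hence $\T=\langle G_s\rangle$.
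\end{proof}

\begin{thm}\label{varieties} For a smooth complex projective variety $X$, the following conditions are equivalent:
\begin{enumerate}
\item $D^b(X)$ embeds into $D^b_c(M,\CC)$ for a compact real analytic manifold $M$, which may be taken to be a sphere.
\item $D^b(X)$ embeds into $D^b(P,\CC)$ for a finite space $P$.
\item $X$ is defined over $\Qb$, and $D^b(X)$ embeds into an exceptional $\CC$-category.
\end{enumerate}
\end{thm}

\begin{proof} The category $D^b(X)$ has a generator and is saturated \cite{BVdB}. In particular, (1) and (2) are equivalent by Proposition \ref{manifolds}.

(2) $\Rightarrow$ (3). The category $D^b(P,\CC)$ is exceptional, which gives the second part of (3). Being saturated, $D^b(X)$ is admissible in $D^b(P,\CC)$, so it is defined over a number field by Proposition \ref{rigid}. Therefore the categories $D^b(X^\sigma)$, for $\sigma\in\Aut(\CC)$, fall into finitely many equivalence classes. A smooth complex projective variety is derived equivalent to at most countably many others \cite{AnelToen}. So the conjugates $X^\sigma$ fall into countably many isomorphism classes. A projective variety with this property is defined over $\Qb$ \cite{GonzalezDiez}.

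(3) $\Rightarrow$ (2). Write $X=X_0\otimes_{\Qb}\CC$ and $D^b(X_0)=\Perf\Lambda$, where $\Lambda$ is a smooth and proper dg algebra over $\Qb$. Let $\Perf\A$ be the exceptional $\CC$-category. The embedding is given by a $\Lambda$-$\A$-bimodule $K$, perfect over $\A$, such that $\Lambda\otimes\CC\to\Hom_\A(K,K)$ is an equivalence. Since $\Lambda$ is smooth, $K$ is a perfect bimodule.

By \ref{Subsect-Exceptional}(b), $\A$ and $K$ descend to a finitely generated $\Qb$-subalgebra $O\subset\CC$. The morphism of perfect complexes $\Lambda\otimes O\to\Hom_\A(K,K)$ becomes an equivalence after enlarging $O$. Specializing at a $\Qb$-point of $O$, we embed $D^b(X_0)$ into an exceptional $\Qb$-category. Now extend scalars to $\CC$ and apply Theorem \ref{main}.
\end{proof}

\begin{exs} \begin{enumerate}
\item Grassmannians, varieties of flags in a vector space and quadrics have full exceptional collections \cite{Kapranov} and are defined over $\mathbb Q$. Their derived categories therefore embed into the constructible derived category of a sphere.
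\item Every rational surface has a full exceptional collection \cite{Orlov92}. So its derived category embeds into that of a finite space if and only if the surface is defined over $\Qb$. In particular, the property is not invariant under deformations.
\end{enumerate}
\end{exs}

\begin{rem} In the preprint \cite{Efimov}, Efimov shows that a smooth and proper dg category embeds into one with a full exceptional collection if and only if the class of its diagonal in $K_0$ is a sum of exterior products. With this result, which is not used above, condition (3) takes the following form: $X$ is defined over $\Qb$, and $[\OO_\Delta]$ lies in the image of $K_0(X)\otimes K_0(X)\to K_0(X\times X)$.
\end{rem}

\section{Equivalences}\label{Section-Equivalences}

Here $k$ is again an arbitrary algebraically closed field. For positive integers $a,b,c$, let $P_{a,b,c}$ be the poset with three levels, of $a$, $b$ and $c$ elements, in which $x<y$ if and only if $x$ lies on a lower level than $y$.

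\begin{prop}\label{growth} Let $P=P_{a,b,c}$ and $h=(a-1)(b-1)(c-1)$. Let ${\sf S}$ be the Serre functor of $D^b(P,k)$, $k_P$ the constant sheaf and $w$ a minimal element. Then
\[ \dim H^{-2m}({\sf S}^mk_P)_w\geq h^m\qquad\text{for all } m\geq 1.\]
\end{prop}

\begin{proof} The standard resolution of a sheaf $F$ on a finite space (\cite{Sancho}, \S 2.3) is, over a field, an injective resolution. It computes $\Ext^l(M,F)$ by a complex with terms
\[ \prod_{x_0<\dots<x_l}\Hom_k(M_{x_0},F_{x_l}).\]
By Serre duality, $({\sf S}M)_p$ is dual to $\Hom(M,k_{U_p})$. For a sheaf $M$, the complex ${\sf S}M$ therefore lies in degrees $-2,-1,0$. If we put $\tau M=H^{-2}({\sf S}M)$, then $H^{-2m}({\sf S}^mM)=\tau^mM$.

Let $x,y,z$ run over the lower, middle and upper levels. Let $H(M)$ be the space of families $f_{xyz}\in M_x$ such that
\[ \sum_xf_{xyz}=0\ \text{ in } M_y,\qquad\sum_yf_{xyz}=0,\qquad\sum_zf_{xyz}=0,\]
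for all values of the remaining indices. The functor $H$ depends only on the restriction of $M$ to the two lower levels, and it preserves monomorphisms. If that restriction is constant with value $W$, then $\dim H(M)=h\dim W$.

Let $p$ lie on one of the two lower levels. Dualizing the complex above, we see that $(\tau M)_p$ is the space of families satisfying the first two conditions, and the third one for $y\geq p$. The restriction morphisms between these spaces are the inclusions. Hence $(\tau M)_w=H(M)$, and on the two lower levels $\tau M$ contains the constant sheaf with value $H(M)$. It follows that $\dim H(\tau M)\geq h\dim H(M)$. Since $\dim H(k_P)=h$, the statement follows by induction.
\end{proof}

\begin{thm}\label{surfaces} Let $X$ be a smooth projective curve or surface over $k$. There is no finite space $P$ such that $D^b(X)$ and $D^b(P,k)$ are equivalent as $k$-linear triangulated categories.
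\end{thm}

\begin{proof} Suppose that there is one, with $n$ elements. It is connected, because $D^b(X)$ is indecomposable. Moreover $n={\rm rank}\,K_0(X)\geq\dim X+1$. In the basis given by the $k_{U_p}$, the matrix of the Euler form $\chi$ is the transpose of the incidence matrix $\zeta$, where $\zeta_{pq}=1$ if $p\leq q$ and $\zeta_{pq}=0$ otherwise. The matrix $\zeta-\zeta^t$ has a nonzero entry in every row, and all its nonzero entries are $\pm1$.

By the Riemann--Roch theorem,
\[ \chi(E,F)-\chi(F,E)={\rm rk}(E)\,\delta(F)-{\rm rk}(F)\,\delta(E),\]
where $\delta=2\deg$ on a curve and $\delta=-K_X\cdot c_1$ on a surface. On a curve this form takes only even values, which is a contradiction.

Let $X$ be a surface. There are nonzero vectors $v_p\in\ZZ^2$ such that $\zeta_{pq}-\zeta_{qp}=\det(v_p,v_q)$. Two distinct elements are incomparable if and only if their vectors are proportional. So being equal or incomparable is an equivalence relation. This implies that $P$ is divided into levels, with $p<q$ exactly when $p$ lies on a lower level than $q$. A chain of four elements would give a principal submatrix of $\zeta-\zeta^t$ with Pfaffian $1$, whereas $\zeta-\zeta^t$ has rank $2$. Hence there are two or three levels. Let their sizes be $a,b,c$, with $c=0$ if there are two.

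The Serre functor $-\otimes\omega_X[2]$ acts unipotently on $K_0(X)$, so its trace is $n$. Computed on $P$, this trace is
\[ {\rm tr}(\zeta^{-1}\zeta^t)=\sum_{p\leq q}(\zeta^{-1})_{pq}=n-ab-bc-ca+abc.\]
Therefore $abc=ab+bc+ca$. This excludes $c=0$, so $P=P_{a,b,c}$, and it gives
\[ h=(a-1)(b-1)(c-1)=n-1\geq 2.\]
By Proposition \ref{growth}, the total dimension of $\Ext^*(k_{U_w},{\sf S}^mk_P)$ grows exponentially with $m$. But for any $E,F\in D^b(X)$, the total dimension of $\Ext^*(E,F\otimes\omega_X^m)$ is $O(m^2)$. This is a contradiction.
\end{proof}

\begin{rem} The proof uses that the antisymmetric part of the Euler form has rank at most two, which is special to curves and surfaces. We do not know whether a smooth projective variety of dimension at least three can be derived equivalent to a finite space. By Theorem \ref{varieties}, a complex one would be defined over $\Qb$.
\end{rem}

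\end{document}
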